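\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Absence of gaps for quasi-periodic operators]{On the absence of spectral gaps for quasi-periodic operators on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $d\ge2$ the spectrum of the Laplacian on $\Z^d$ plus a small analytic quasi-periodic potential is a single interval, for all frequencies outside a set of small measure. This is the Bethe--Sommerfeld property for quasi-periodic lattice operators. The same holds at large coupling, on a lattice of any dimension, for analytic potentials on $\T^d$ whose maximum and minimum are unique and nondegenerate. The proof carries the elimination and factorization scheme of Goldstein, Schlag, and Voda~\cite{GSV16} over to higher-dimensional lattices, and adds an elimination of double resonances that works on all level sets of an eigenvalue at once.
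\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bethe and Sommerfeld predicted in the 1930s that a periodic Schr\"odinger operator in more than one dimension has only finitely many spectral gaps. For smooth potentials on $\R^d$ this is a theorem of Parnovski~\cite{Par08}. A lattice operator has no high energies, and weak coupling takes their place. Han and Jitomirskaya~\cite{HanJit18}, following Kr\"uger~\cite{Kru11} and Embree, Fillman~\cite{EmbFil19}, proved that a small periodic potential on $\Z^d$, $d\ge2$, opens at most one gap, and none if some period is odd. The required smallness depends on the periods, so nothing follows for quasi-periodic potentials.

\smallskip

Two quasi-periodic results are closest to ours. Karpeshina, Parnovski, and Shterenberg~\cite{KPS} proved that the spectrum on $\R^d$ contains a half-line when the potential is a trigonometric polynomial with generic frequencies. Goldstein, Schlag, and Voda~\cite{GSV19} proved that on $\Z$ the spectrum of a large generic multi-frequency potential is an interval, as conjectured by Chulaevsky and Sinai~\cite{ChuSin89}; see also~\cite{Pia26}. On higher-dimensional lattices, localization at large coupling is known from \cite{BGS02,Bou07,JLS20}. As the introduction of \cite{KPS} points out, these works leave open whether the spectrum is a Cantor set, an interval, or something in between. At weak coupling, the only interval results we know concern separable almost Mathieu potentials~\cite{Tak21} and the Aubry duals of the operators in \cite{GSV19}, whose potential is a single cosine. Cantor spectrum does occur in higher dimensions, see \cite{DFG19,HLQZ26,KacPS26}.

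\smallskip

In this paper we show that the spectrum is an interval in both regimes. We fix $d\ge2$ and $\nu\ge1$ and consider the operators
\begin{equation}\label{eq:H}
[H(x)\psi](n)=\eps\sum_{k\in\Z^\nu}t(n-k)\psi(k)+W(x+\omega n)\psi(n),\qquad n\in\Z^\nu .
\end{equation}
Here $W$ is real analytic on $\T^d=\R^d/\Z^d$, the frequency $\omega$ is a matrix in $\cM=[0,1]^{d\times\nu}$, and for some $\gamma\in(0,1]$
\begin{equation}\label{eq:t}
t(0)=0,\qquad t(-n)=\overline{t(n)},\qquad |t(n)|\le e^{-3\gamma|n|}.
\end{equation}
With nearest neighbor hopping, $\eps^{-1}H(x)$ is a Schr\"odinger operator on $\Z^\nu$ at large coupling. With $W(x)=2\sum_j\cos2\pi x_j$, the operator $H(x)$ is the Aubry dual of a Schr\"odinger operator on $\Z^d$ at weak coupling. We always assume that $1$ and the entries of $\omega$ are rationally independent. Then $\Sigma_\omega=\spec H(x)$ does not depend on $x$.

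\smallskip

To place an energy $E$ in $\Sigma_\omega$ we follow a level set of one finite-volume eigenvalue through a sequence of scales, as in \cite{Kru12,GSV19,KPS}. At each scale we need a point $x$ of the level set such that none of the new phases $x+\omega n$ is resonant. We control the resonant phases by the method of \cite{GSV16}. Bourgain's elimination of multiple resonances~\cite{Bou07} yields boxes with few resonant sites. On such a box the determinant factors locally through a polynomial of low degree, and Cartan's estimate is applied to that polynomial. In \cite{GSV16} this rests on transfer matrices, which we replace by a maximum principle.

\smallskip

The outcome is that for each $E$ the resonant phases have small measure. This is not enough, since a level set has measure zero. Averaging over the shift $y=\omega n$ protects any one level set, but we have to protect all of them with the same $\omega$. The main new point is the following. Suppose that every $y$ in a cube moves a piece of some level set into the resonant set. The energy is one-dimensional and $d\ge2$, so a whole curve of shifts does this to the \emph{same} level set. A curved hypersurface moving along a curve sweeps out positive volume, which contradicts the measure estimate. Flat pieces, such as the straight level lines of $\cos2\pi x_1+\cos2\pi x_2$ at zero energy, fill a set of lower dimension in $(x,E)$. They are removed by a dimension count.

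\medskip

Our main results are as follows. We write $(\Delta\phi)(m)=\sum\phi(m')$, with the sum over the $2d$ nearest neighbors of $m\in\Z^d$.

\begin{thm}\label{thm:A}
Let $d\ge2$, $\nu\ge1$, $\alpha>0$, and let $V$ be real analytic on $\T^\nu$. For any $0<\eps\le\eps_0(V,d,\alpha)$ there exists $\Omega_\eps\subset\cM$, $\mes\Omega_\eps<\alpha$, such that for all $\omega\in\cM\setminus\Omega_\eps$ and $\theta\in\T^\nu$ the spectrum of
\[
\Delta+\eps V(\theta+\omega^{\mathsf T}m)\quad\text{on }\ell^2(\Z^d)
\]
is an interval.
\end{thm}

No genericity is asked of $V$. Theorem~\ref{thm:A} follows by duality from the next result, which also covers large coupling.

\begin{thm}\label{thm:B}
Assume that $W$ attains its maximum at a single point and its minimum at a single point, and that its Hessian is nondegenerate at both. Let $\alpha>0$. For any $0<\eps\le\eps_0(W,\nu,\gamma,\alpha)$ there exists $\Omega_\eps\subset\cM$, $\mes\Omega_\eps<\alpha$, such that $\Sigma_\omega$ is an interval for all $\omega\in\cM\setminus\Omega_\eps$.
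\end{thm}

The assumption on the extrema is needed only at the two edges. Call $W$ \emph{one-dimensional} if $W(x)=w(\xi\cdot x)$ for some function $w$ and some $\xi\in\R^d$.

\begin{thm}\label{thm:C}
Assume that $W$ is not one-dimensional. Let $\alpha>0$. For any $0<\eps\le\eps_0(W,\nu,\gamma,\alpha)$ there exists $\Omega_\eps\subset\cM$, $\mes\Omega_\eps<\alpha$, such that
\[
[\min W+\alpha,\max W-\alpha]\subset\Sigma_\omega\qquad\text{for all }\omega\in\cM\setminus\Omega_\eps .
\]
\end{thm}

The hypothesis of Theorem~\ref{thm:C} cannot be dropped. For $\nu=1$, nearest neighbor hopping and $W=\cos2\pi x_1$, we get the almost Mathieu operator, whose spectrum is a Cantor set~\cite{AviJit09}. All three theorems are metric in the frequency, and $\Omega_\eps$ depends on the operator. We make no claim for a prescribed Diophantine frequency, which \cite{GS​V19} allows on $\Z$, or for null families such as diagonal matrices $\omega$.

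\section{Basic Tools}

From now on $W$ is not one-dimensional. This follows from the hypothesis of Theorem~\ref{thm:B}. We use $|\cdot|$ for the sup-norm and $\|\cdot\|$ for the distance to $0$ on $\T^d$. Cubes are parallel to the axes. We set
\[
Q_L=\{n\in\Z^\nu:|n|\le L\},\qquad J=[\min W-1,\max W+1].
\]
The restriction of $H(x)$ to $\Lambda\subset\Z^\nu$ is $H_\Lambda(x)$. The constants $C,c>0$ depend only on $W,d,\nu,\gamma$ and may change from line to line.

\subsection{Semialgebraic Sets}

A semialgebraic set has degree at most $B$ if it is described by $s$ polynomials of degree at most $s'$ with $ss'\le B$. We always take $B$ large, and we identify $\T^d$ with $[0,1)^d$. We use the following standard facts, see \cite[Ch.~9]{Bou05}, \cite{BPR06}, and \cite{Won93} for the last one.

\begin{itemize}
\item[(S1)] A set defined by a fixed first-order formula from sets of degree at most $B$ has degree at most $B^C$. It has at most $B^C$ connected components, and these are path connected.
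\item[(S2)] Over its image, a projection of a set of degree $B$ has a semialgebraic section of degree at most $B^C$. A semialgebraic function on an open set is $C^1$ outside a null set.
\item[(S3)] If $Y\subset[-C,C]^k$ has degree $B$, then the $\delta$-neighborhood of $\partial Y$ has measure at most $B^C\delta$. In particular, $\mes Y\le B^C\delta$ if $Y$ contains no cube of side $\delta$.
\end{itemize}

The next lemma is a form of the method of steep planes from \cite{BouGol00,Bou05}. We write $T_\omega$ for the section of $T$ over $\omega$.

\begin{lemma}\label{lem:steep}
Let $T\subset\cM\times\T^d$ have degree $B$, let $0<\delta<1$ and $1\le K\le K'$. The set of $\omega$ such that $T_\omega$ contains no cube of side $\delta$, and $\omega n\in T_\omega$ for some $K\le|n|\le K'$, has measure at most
\[
B^CK^{-1}+(BK')^C\delta .
\]
If $T_\omega$ does not depend on $\omega$, the first term can be omitted.
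\end{lemma}

\begin{proof}
The last statement follows from (S3), since $\omega n$ is uniformly distributed on $\T^d$. For the first, it suffices to treat those $n$ with $|n_j|=|n|$ for a given $j$. Freeze all columns of $\omega$ except the $j$-th, which we call $w$. The set $Y_n=\{w:\omega n\in T_\omega\}$ has degree at most $(BK')^C$. By (S3) we may discard all $w$ within $\delta$ of some $\partial Y_n$. Any remaining $w\in Y_n$ belongs to the set $P$ of those $w$ for which there are $y\in[0,1]^d$ and $\tau\in[-1,1]$ with
\begin{equation}\label{eq:plane}
(w+\tau u/K,\ y+u)\in T\qquad\text{for all }|u|\le\delta .
\end{equation}
Indeed, take $y=\omega n$ mod $\Z^d$ and $\tau=K/n_j$.

Choose $y(w),\tau(w)$ on $P$ by (S2). On a coordinate line each component of $y$ has at most $B^C$ intervals of monotonicity, so $\int_P|\partial_iy|\le B^C$. By Chebyshev's inequality and (S3), all $w_0\in P$ outside a set of measure $B^C/K$ have the following property: on $\{|w-w_0|\le1/K\}$ the functions $y,\tau$ are defined and $C^1$, and $|\partial_iy|\le K/(4d)$. Given such a $w_0$ and $|v|\le\delta/2$, the map
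\[
(w,u)\mapsto\big(w_0-\tau(w)u/K,\ v+y(w_0)-y(w)\big)
\]
sends $\{|w-w_0|\le\delta/K,\ |u|\le\delta\}$ into itself. At a fixed point, \eqref{eq:plane} reads $(w_0,y(w_0)+v)\in T$. So the section of $T$ over $w_0$ contains a cube of side $\delta$.
\end{proof}

\subsection{Cartan's Estimate and Sublevel Sets}

\begin{lemma}\label{lem:cartan}
Let $x_0\in\R^d$, and let $P$ be holomorphic with $|P|\le1$ on $\{z\in\C^d:|z-x_0|<20h\}$. Assume $|P(x_1)|\ge e^{-A}$ for some real $x_1$ with $|x_1-x_0|\le h$. Then for $s\ge1$,
\[
\mes\{x\in\R^d:|x-x_0|\le h,\ |P(x)|<e^{-CsA}\}\le Ch^de^{-s}.
\]
\end{lemma}

\begin{proof}
Apply Cartan's estimate \cite[Lecture 11]{Lev96} on each line through $x_1$ and integrate in polar coordinates.
\end{proof}

For orthonormal $e,e'\in\R^d$ we measure the curvature of level sets by
\[
\kappa[f]=f_{ee}f_{e'}^2-2f_{ee'}f_ef_{e'}+f_{e'e'}f_e^2 ,
\]
where subscripts denote directional derivatives. We can fix $e,e'$ so that $\kappa[W]\not\equiv0$. Otherwise, taking $e'$ normal and $e$ tangent, we see that near a regular point all level sets of $W$ are pieces of hyperplanes. By analyticity $W$ is constant on the whole of each such hyperplane. The hyperplanes are then disjoint, hence parallel, and $W$ is one-dimensional. Since $\kappa[W]$ vanishes at critical points, it is not constant.

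\begin{lemma}\label{lem:sublevel}
There exist $p\ge4$ and $c_0>0$ with the following property. Let $g$ be $W$ or $\kappa[W]$. Let $\phi$ be a function on a cube of radius at most $c_0$ such that $\|\phi-g-a\|_{C^{p-2}}\le c_0$ for some constant $a$. Then $\mes\{|\phi|\le\delta\}\le C\delta^{1/p}$ for $0<\delta<1$.
\end{lemma}

\begin{proof}
By analyticity and compactness, on any small cube some fixed directional derivative of $g$, of order between $1$ and $p-2$, is at least $c$ in modulus. The same is then true of $\phi$. Apply the one-variable sublevel estimate along that direction.
\end{proof}

\subsection{Regular Sites}

Let
\[
\|g\|_*^2=C\sum_n(1+|n|)^{2\nu}e^{2\gamma|n|}|g(n)|^2 ,
\]
with $C$ so large that $\sum e^{\gamma|n|}|g(n)|\le\|g\|_*$. Convolution with $t$ is bounded in this norm. A \emph{domain} is a finite rectangle in $\Z^\nu$ with at most one point removed.

\begin{defi}
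For a domain $\Lambda\subset Q_L$ containing $0$, and real $x,E$, set
\[
\Phi_{L,\Lambda}(x,E)=\min_{\operatorname{supp}g\subset\Lambda}\Big(\big\|\mathbf 1_{\Lambda\cup Q_L^c}\big((H(x)-E)g-\delta_0\big)\big\|_*^2+e^{-2L}\|g\|_*^2\Big)^{1/2}.
\]
We call $(x,E)$ \emph{$L$-regular} if $\Phi_{L,\Lambda}(x,E)\le\frac12(1-e^{-L})$ for all such $\Lambda$. A site $n$ is $L$-regular for $(x,E)$ if $(x+\omega n,E)$ is $L$-regular. We write $S_L=S_L(\omega)\subset\T^d\times J$ for the set of pairs that are not $L$-regular.
\end{defi}

Throughout, all scales exceed a large constant $L_*$.

\begin{lemma}\label{lem:S}
{\normalfont(a)} If $(x,E)$ is $L$-regular and $|x'-x|,|E'-E|\le e^{-3L}$, then $(x',E')$ is $(L+1)$-regular. In particular $\overline{S_{L+1}}\subset S_L$.

\noindent{\normalfont(b)} If $L\le\log(1/\eps)$ and $(x,E)\in S_L$, then $|W(x)-E|<e^{-L/2}$.

\noindent{\normalfont(c)} There is $\tilde S_L\subset\cM\times\T^d\times J$ of degree at most $L^C$ whose section over $\omega$, also denoted by $\tilde S_L$, satisfies $S_{L+1}\subset\tilde S_L\subset S_{L-1}$. If $\eps\le e^{-3L}$, this section does not depend on $\omega$.
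\end{lemma}

\begin{proof}
(a) For $\Lambda\subset Q_{L+1}$ we have $\Phi_{L+1,\Lambda}\le\Phi_{L,\Lambda\cap Q_L}$. The minimizer at scale $L$ obeys $\|g\|_*\le e^L/2$. So a perturbation of $H(x)-E$ of norm $Ce^{-3L}$ raises $\Phi_{L,\Lambda\cap Q_L}$ by at most $Ce^{-2L}$. This is less than the increase of the threshold.

(b) If $|W(x)-E|\ge e^{-L/2}$, take $g=\delta_0/(W(x)-E)$.

(c) Truncating Fourier and Taylor series, replace $W(x+\omega n)$, $n\in Q_L$, by real polynomials in $(x,\omega)$ of degree at most $L^C$, with error at most $e^{-3L}$. For $n=0$ use a polynomial in $x$ alone. If $\eps\le e^{-3L}$, also replace $\eps$ by $0$; the minimizer is then a multiple of $\delta_0$. Define $\tilde S_L$ as $S_L$, using the modified operator. There are at most $L^C$ domains, and each $\Phi^2$ is a ratio of Gram determinants of size at most $L^C$. This bounds the degree. The inclusions follow as in (a).
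\end{proof}

\begin{lemma}\label{lem:max}
Let $\Lambda$ be a domain and write $H_\Lambda=H_\Lambda(x)$. Regularity refers to $(x,E)$.

\noindent{\normalfont(a)} If $n\in\Lambda$ is $L$-regular, then for any $\psi:\Lambda\to\C$,
\begin{multline}\label{eq:max}
|\psi(n)|\le e^L\max_{|k-n|\le L}e^{-\gamma|k-n|}|(H_\Lambda-E)\psi(k)|\\
+\tfrac23\max_ke^{-(\gamma+L^{-3})|k-n|}|\psi(k)| .
\end{multline}

\noindent{\normalfont(b)} If all sites of $\Lambda$ are $L$-regular, then $\dist(E,\spec H_\Lambda)\ge e^{-L}/3$.

\noindent{\normalfont(c)} If all but at most $D$ sites of $\Lambda$ are $L$-regular and $|\Lambda|\le e^L$, then $H_\Lambda$ has at most $D$ eigenvalues within $e^{-2L}$ of $E$.
\end{lemma}

\begin{proof}
(a) Translate so that $n=0$. Let $g$ be the minimizer for $\Lambda\cap Q_L$, and let $\rho=(H_\Lambda-E)g-\delta_0$. Then
\[
\psi(0)=\langle(H_\Lambda-E)\psi,g\rangle-\langle\psi,\rho\rangle,\quad \sum e^{\gamma|k|}|g(k)|\le e^L,\quad\sum e^{\gamma|k|}|\rho(k)|\le\tfrac12 .
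\]
By \eqref{eq:t}, $|\rho(k)|\le e^{4L-3\gamma|k|}$ for $|k|>L$. Splitting the sum at $|k|=L^2$, we get $\sum e^{(\gamma+L^{-3})|k|}|\rho(k)|\le\frac23$.

(b), (c) If $|\psi|$ is maximal at a regular site, then (a) gives $\|\psi\|_\infty\le3e^L\|(H_\Lambda-E)\psi\|_\infty$. This proves (b). If (c) failed, the spectral subspace would contain some $\psi\ne0$ vanishing at all irregular sites. Then $\|\psi\|_\infty\le3e^{-L}|\Lambda|^{1/2}\|\psi\|_\infty$, which is absurd.
\end{proof}

\section{Elimination of Multiple Resonances}

Let $\sigma\in(0,1/2]$ be a constant, to be fixed after Lemma~\ref{lem:drop}. We say that (LDT) holds at scale $L$ for the frequency $\omega$ if
\[
\mes\{x\in\T^d:(x,E)\in S_L\}\le e^{-L^\sigma}\qquad\text{for all }E\in J .
\]
By Lemmas~\ref{lem:S}(b) and \ref{lem:sublevel}, this is true for every $\omega$ when $L\le\log(1/\eps)$.

Let $X=[-1,2]^d\times J$. We call a subset of $X$ \emph{$(k,\delta)$-thin} if none of its projections onto $k$ of the $d+1$ coordinates contains a cube of side $\delta$. Every set is $(d+2,\delta)$-thin, and $(0,\delta)$-thin means empty. The next lemma says that each new resonance costs one dimension. It is our version of \cite[Lemmas 1.18, 1.20]{Bou07}.

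\begin{lemma}\label{lem:drop}
Let $\cA\subset\cM\times X$ have degree $B$. Let $0\le k\le d+1$, $1\le K\le K'$, $\ell'+2\le\ell\le B$, and $\ell''=\lfloor(\ell')^{\sigma/2}\rfloor$. Assume that $\ell''$ is large and $\log(BK')\le(\ell'')^{2/3}$. Outside a set of $\omega$ of measure at most $B^CK^{-1}+e^{-\ell''}$ the following is true. If {\normalfont(LDT)} holds at scale $\ell'$ and $\cA_\omega$ is $(k+1,e^{-6\ell'})$-thin, then for all $K\le|n|\le K'$ the set
\[
\{(x,E)\in\cA_\omega:(x+\omega n,E)\in\tilde S_\ell\}
\]
is $(k,e^{-6\ell''})$-thin. The constant $C$ does not depend on $\sigma$. If $\cA_\omega$ and $\tilde S_\ell$ do not depend on $\omega$, the term $B^CK^{-1}$ can be omitted.
\end{lemma}

\begin{proof}
Let $\cA_\omega(y)=\{(x,E)\in\cA_\omega:(x+y,E)\in\tilde S_\ell\}$. Let $T$ be the set of $(\omega,y)$ for which $\cA_\omega(y)$ is not $(k,e^{-6\ell''})$-thin. It has degree at most $B^C$.

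Fix $\omega$ satisfying the two hypotheses, and a projection $\pi$ onto $k$ coordinates. By (S3), each projection of $\cA_\omega$ onto $k+1$ coordinates has measure at most $B^Ce^{-6\ell'}$. Hence, for all $u$ outside a set of measure $B^Ce^{-3\ell'}$, each of the at most $B^C$ components of $\cA_\omega\cap\pi^{-1}(u)$ has diameter at most $e^{-3\ell'}$. (For $k=0$ there is one $u$, of unit mass, and it is not exceptional.) Pick a point $(x_i,E_i)$ in each component. If $u\in\pi\cA_\omega(y)$, then $(x_i+y,E_i)\in S_{\ell'}$ for some $i$, by Lemma~\ref{lem:S}. So (LDT) and Fubini's theorem give
\[
\int_{\T^d}\mes\pi\cA_\omega(y)\,dy\le B^C\big(e^{-3\ell'}+e^{-(\ell')^\sigma}\big).
\]
Therefore $\mes T_\omega\le B^C\exp(6k\ell''-(\ell'')^2)<e^{-2d\ell''}$. Now apply Lemma~\ref{lem:steep} with $\delta=e^{-2\ell''}$.
\end{proof}

Let $\beta\ge10$ be a large integer, determined in the next proof, and set
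\[
q=d+2,\qquad b=\beta^q,\qquad\sigma=\frac1{2b}.
\]
To a large integer $M$ we attach the scales
\[
R_i=M^{\beta^i}\quad(0\le i\le q),\qquad\ell=\big\lceil(\log M)^{2(3/\sigma)^q}\big\rceil .
\]
This notation is in force until the end of Section~\ref{sec:LDT}.

\begin{defi}
The box $Q_R$ is (NDR) for $(x,E)$ if all sites with $R^{1/(10\nu)}<|n|\le R$ are $\ell$-regular for $(x,E)$.
\end{defi}

The name, for ``no double resonances'', is taken from \cite{GSV16}.

\begin{prop}\label{prop:NDR}
For large $M$, outside a set of $\omega$ of measure at most $M^{-2}$, the following is true. If {\normalfont(LDT)} holds at all scales up to $M$, then for every $(x,E)\in\T^d\times J$ one of the boxes $Q_{R_1},\dots,Q_{R_q}$ is {\normalfont(NDR)}.
\end{prop}

\begin{proof}
Let $L_0=\ell-3$ and $L_{j+1}=\lfloor L_j^{\sigma/2}\rfloor$, so that $L_q\ge(\log M)^2$. For $R_i^{1/(10\nu)}<|n_i|\le R_i$ consider
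\[
\cA_\omega(n_1,\dots,n_j)=\{(x,E)\in X:(x+\omega n_i,E)\in\tilde S_{\ell-1}\text{ for all }i\le j\}.
\]
Jointly in $(\omega,x,E)$, this set has degree at most $R_j^C$. We claim that it is $(q-j,e^{-6L_j})$-thin. For $j=0$ there is nothing to prove. To pass from $j$ to $j+1$, apply Lemma~\ref{lem:drop} to each of the at most $R_j^C$ tuples, with $\ell'=L_j$, $K=R_j^{\beta/(10\nu)}$, and $K'=R_{j+1}$. The excluded frequencies have measure at most
\[
R_j^C\big(R_j^{-\beta/(10\nu)}+e^{-(\log M)^2}\big).
\]
Here $C$ does not depend on $\beta$ or $\sigma$, so we can fix $\beta$ to make this less than $M^{-3}$ for large $M$. For $j=q$ the claim says that all the sets are empty. Since $S_\ell\subset\tilde S_{\ell-1}$, we are done.
\end{proof}

\section{Factorization under (NDR) Condition and Large Deviations}\label{sec:LDT}

In the next two lemmas $R$ is one of $R_1,\dots,R_q$, the box $Q_R$ is (NDR) for $(x_0,E)$, and $D=3^\nu R^{1/10}$. For a domain $\Lambda\subset Q_R$ we write
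\[
d_\Lambda(x)=\dist(E,\spec H_\Lambda(x)).
\]
The first lemma is the factorization of \cite[Section 5]{GSV16} in our setting.

\begin{lemma}\label{lem:factor}
There is a holomorphic function $P$ on $\{|z-x_0|<e^{-3\ell}\}$ such that $|P|\le1$ and, for real $x$ in this set,
\[
|P(x)|\ge\min(d_\Lambda(x),1)^D,\qquad d_\Lambda(x)\ge\min(|P(x)|,e^{-3\ell}).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:max}(c), $H_\Lambda(x_0)$ has at most $D$ eigenvalues within $e^{-2\ell}$ of $E$. So there is a circle centered at $E$, with radius between $e^{-2\ell}/4$ and $3e^{-2\ell}/4$, at distance at least $ce^{-2\ell}/D$ from $\spec H_\Lambda(x_0)$. This distance is much larger than $\|H_\Lambda(z)-H_\Lambda(x_0)\|\le Ce^{-3\ell}$. Hence $H_\Lambda(z)$ has no eigenvalues on the circle, and the number of its eigenvalues $E_j(z)$ inside is constant and at most $D$. Their power sums are contour integrals, so they are holomorphic in $z$. Take $P(z)=\prod_j(E-E_j(z))$. Each factor has modulus at most $1$, and all other eigenvalues are at distance at least $e^{-3\ell}$ from $E$.
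\end{proof}

\begin{lemma}\label{lem:decay}
If $|x-x_0|\le e^{-3\ell}$ and $d_\Lambda(x)\ge e^{-\sqrt R}$ for all domains $\Lambda\subset Q_R$ containing $0$, then $(x,E)$ is $R$-regular.
\end{lemma}

\begin{proof}
Let $g=(H_\Lambda(x)-E)^{-1}\delta_0$ and $\gamma'=\gamma+(\ell+1)^{-3}$. The sites of $\Lambda$ with $|n|>R^{1/(10\nu)}$ are $(\ell+1)$-regular for $(x,E)$, and at these sites the first term of \eqref{eq:max} vanishes for $\psi=g$. So $e^{\gamma'|n|}|g(n)|$ cannot be maximal there. It follows that $|g(n)|\le\exp(3\sqrt R-\gamma'|n|)$ on $\Lambda$. The function $(H(x)-E)g-\delta_0$ vanishes on $\Lambda$. By \eqref{eq:t} it is bounded by $C\exp(3\sqrt R-\gamma'|n|)$ outside $Q_R$. Thus
\[
\Phi_{R,\Lambda}(x,E)\le R^C\exp\big(3\sqrt R-R(\ell+1)^{-3}\big)\le1/4 .\qedhere
\]
\end{proof}

Part (a) of the next proposition is a variant of the large deviation theorems in \cite{Bou07,JLS20}. Part (b) will be used at the edges of the spectrum.

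\begin{prop}\label{prop:LDT}
Outside a set of $\omega$ whose measure tends to $0$ with $\eps$, the following statements hold for all $L\ge L_*$.

\noindent{\normalfont(a)} {\normalfont(LDT)} holds at scale $L$.

\noindent{\normalfont(b)} If $(x,E)\in S_L$, then $\dist(E,\spec H_\Lambda(x))<e^{-L^\sigma}$ for some $\Lambda\subset Q_L$.
\end{prop}

\begin{proof}
Remove the exceptional sets of Proposition~\ref{prop:NDR} for all $M\ge\lfloor(\log1/\eps)^{1/b}\rfloor$. For $L\le\log(1/\eps)$ both statements follow from Lemma~\ref{lem:S}(b). Let $L$ be larger, assume (a) at all smaller scales, and put $M=\lfloor L^{1/b}\rfloor$. Then $R_i\le L$ for all $i$. Statement (b) follows from Proposition~\ref{prop:NDR} and Lemma~\ref{lem:decay} with $x_0=x$.

For (a), fix $E$ and cover $\T^d$ by $Ch^{-d}$ cubes of radius $h=e^{-4\ell}$. Let $x_0$ be the center of one of them, and let $Q_R$ be (NDR) for $(x_0,E)$. Since $|Q_R|e^{-M^\sigma}<h^d$, (LDT) at scale $M$ gives a point $x_1$ of the cube for which all sites of $Q_R$ are $M$-regular. For any domain $\Lambda\subset Q_R$, Lemmas~\ref{lem:max}(b) and \ref{lem:factor} yield $|P(x_1)|\ge e^{-2MD}$. By Lemma~\ref{lem:cartan} with $s=M$,
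\[
|P(x)|\ge e^{-CM^2D}\ge e^{-\sqrt R}
\]
on the cube, outside a set of measure $Ch^de^{-M}$. At such points $d_\Lambda(x)\ge e^{-\sqrt R}$. Sum over domains and cubes, and apply Lemma~\ref{lem:decay}. We get
\[
\mes\{x:(x,E)\in S_L\}\le L^Ce^{-M}\le e^{-L^\sigma}.\qedhere
\]
\end{proof}

\section{The Eigenvalue Equation at a Nonresonant Phase}

Let $Q_N'=Q_N\setminus\{0\}$. When the inverse exists, set $u_N=(H_{Q_N'}(x)-E)^{-1}(t|_{Q'_N})$ and
\[
F_N(x,E)=W(x)-E-\eps^2\sum_{n\in Q_N'}t(-n)u_N(n)=\frac{\det(H_{Q_N}(x)-E)}{\det(H_{Q_N'}(x)-E)} .
\]
In particular $F_0(x,E)=W(x)-E$.

\begin{lemma}\label{lem:patch}
Let $\ell(\cdot)$ be a nondecreasing integer function with $L_*\le\ell(j)\le\max(A,\sqrt j)$, and let $\eps\le\eps_0(A)$. Assume that each site $n\in Q_N'$ is $\ell(|n|)$-regular for $(x_0,E_0)$. Then for complex $(x,E)$ within $e^{-3\ell(N)}$ of $(x_0,E_0)$,
\begin{equation}\label{eq:res}
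\|(H_{Q_N'}(x)-E)^{-1}\|_{\ell^\infty\to\ell^\infty}\le6e^{\ell(N)} .
\end{equation}
On the real cube of radius $e^{-4\ell(N)}$ about $(x_0,E_0)$ we have:

\noindent{\normalfont(a)} $\|F_N-F_M\|_{C^p}\le\eps e^{-\gamma M/2}$ for $0\le M\le N$;

\noindent{\normalfont(b)} $\dist(E,\Sigma_\omega)\le|F_N(x,E)|+e^{-\gamma N/2}$;

\noindent{\normalfont(c)} $F_N(x,E)\le0$ if $E\ge\max\Sigma_\omega$.
\end{lemma}

\begin{proof}
Let $1\le M\le N$, let $(x,E)$ be complex and within $e^{-3\ell(M)}$ of $(x_0,E_0)$, and put $G=H_{Q_M'}(x)-E$. Apply \eqref{eq:max} at $(x_0,E_0)$ and absorb the change of the diagonal into the last term. For $n\in Q_M'$ this gives
\[
|\psi(n)|\le e^{\ell(|n|)}\max_{|k-n|\le\ell(|n|)}e^{-\gamma|k-n|}|G\psi(k)|+\tfrac56\max_ke^{-\gamma|k-n|}|\psi(k)| .
\]
At a maximum of $|\psi|$ we obtain \eqref{eq:res}, with $M$ in place of $N$. Now take $\psi=u_M$ and let $n$ maximize $e^{\gamma|n|}|u_M(n)|$. By \eqref{eq:t} the maximum is at most $6\exp(3\ell(|n|)-2\gamma|n|)$. Hence $|u_M(n)|\le C_Ae^{-\gamma|n|}$ for all $n$.

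The function $G(u_M-u_{M-1})$ is supported on $|n|=M$ and bounded by $C_Ae^{-\gamma M}$. Therefore $|F_M-F_{M-1}|\le C_A\eps^2e^{\ell(M)-\gamma M}$. Cauchy's estimates and summation give (a).

Let $\psi=\delta_0-\eps u_N$, so that $\|\psi\|\ge1$. Then $(H(x)-E)\psi$ equals $F_N\delta_0$ on $Q_N$ and is bounded by $C_A\eps e^{-\gamma|n|}$ outside. This gives (b). Finally, (c) holds because $F_N=\langle(H(x)-E)\psi,\psi\rangle$.
\end{proof}

\section{Elimination of Double Resonances along Level Sets}

In this section $\ell$ is any large integer, and
\[
\eta=\sigma^2/20,\qquad r=\exp(-\ell^\eta).
\]
Fix a small $c_1>0$ and a polynomial $W_0$ with $\|W_0-W\|_{C^p([-2,3]^d)}\le c_1/2$. We call a real rational function $f(x,E)$ \emph{tame} at a point of $X$ if, on the cube of radius $r$ about that point, its denominator does not vanish and $\|f-(W_0-E)\|_{C^p}\le c_1$. This is a first-order condition. Below, $\nabla f$ and $\kappa[f]$ refer to the variable $x$.

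\begin{prop}\label{prop:level}
Let $f=f_\omega(x,E)$ be a real rational function of $(\omega,x,E)$ of degree at most $\ell^{C_1}$, and let $1\le K\le K'\le\exp((\log\ell)^2)$. There is $C_2=C_2(C_1)$ such that for large $\ell$, outside a set of $\omega$ of measure at most $\ell^{C_2}K^{-1}+r$, the following is true. If {\normalfont(LDT)} holds at all scales, then for every $E\in J$ and every $K\le|n|\le K'$ the set
\[
Z(E,n)=\{x\in[-1,2]^d: f\text{ is tame at }(x,E),\ f(x,E)=0,\ (x+\omega n,E)\in\tilde S_\ell\}
\]
projects onto each coordinate hyperplane in a set of measure at most $\exp(-\ell^{2\eta})$. If $f$ and $\tilde S_\ell$ do not depend on $\omega$, the term $\ell^{C_2}K^{-1}$ can be omitted.
\end{prop}

\begin{proof}
Let $\delta=\exp(-\ell^{\sigma/2})$, and let $\mathcal G_\omega\subset X$ be the set of zeros of $f$ at which $f$ is tame. We split it into a flat part, where $|\kappa[f]|<\delta$, and a curved part.

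\smallskip
\emph{Step 1: the flat part.} Cover $\mathcal G_\omega$ by $Cr^{-d-1}$ cubes of radius $cr$ centered at its points. By the implicit function theorem, in each cube $\mathcal G_\omega$ lies on a graph $E=\lambda(x)$ with $\|\lambda\|_{C^p}\le C$. The function $\kappa[f](x,\lambda(x))$ is within $Cc_1$ of $\kappa[W]$ in $C^{p-2}$. By Lemma~\ref{lem:sublevel}, it is less than $\delta$ in modulus only on a set of measure $C\delta^{1/p}$. As $\lambda$ is Lipschitz, every projection of the flat part onto $d$ coordinates has measure at most $Cr^{-d-1}\delta^{1/p}$. So the flat part is $(d,e^{-6\ell'})$-thin with $\ell'=\lfloor\ell^{\sigma/3}\rfloor$.

Apply Lemma~\ref{lem:drop} with $k=d-1$, and note that $\ell''\ge\ell^{\sigma^2/7}$. After removing a set of $\omega$ of measure $\ell^CK^{-1}+r/2$, the flat points with $(x+\omega n,E)\in\tilde S_\ell$ form a $(d-1,e^{-6\ell''})$-thin set. By (S3), they contribute at most $\ell^Ce^{-6\ell''}$ to the measure of each projection of $Z(E,n)$.

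\smallskip
\emph{Step 2: shifts that destroy a curved piece.} Let $T_\omega$ be the set of $y\in\T^d$ for which there is $(z,E)$ in the curved part such that
\begin{equation}\label{eq:T}
|z'-z|\le\delta,\quad f(z',E)=0\qquad\Longrightarrow\qquad(z'+y,E)\in\tilde S_\ell .
\end{equation}
The set $T$ has degree at most $\ell^C$. We claim that $T_\omega$ contains no cube of side $\delta$ when (LDT) holds.

Suppose it does. Then it contains a square of side $c\delta$ parallel to the plane $\Pi$ spanned by $e,e'$. Choose $z(y),E(y)$ on this square by (S2). On a semialgebraic subset of area at least $c\delta^{d+2}$, the function $z(y)$ varies by at most $\delta/4$. By (S2) and (S3), this subset contains a square of side $\rho=\delta^{d+3}$ on which $E(y)$ is continuous.

Let $E_0$ be a median of $E(y)$ on the smaller square. The set $\{E(y)=E_0\}$ projects onto one of the sides in a set of length at least $\rho/2$. Otherwise, the segments across the square that are parallel to a side and miss this set would form a connected set of more than half the area. On it $E(y)-E_0$ would have a constant nonzero sign, contrary to the choice of $E_0$. By (S1), some component of $\{E(y)=E_0\}$ has diameter at least $\rho\ell^{-C}$.

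Put $s=\delta^{d+5}$. That component contains a path from a point $y_1$ to a point $y_1-sv$, where $v\in\Pi$ is a Euclidean unit vector, which stays within $s$ of $y_1$. Write $z_0=z(y_1)$ and $\phi=f(\cdot,E_0)$. By \eqref{eq:T}, for every $y$ on the path,
\begin{equation}\label{eq:path}
|z'-z_0|\le\delta/2,\quad\phi(z')=0\qquad\Longrightarrow\qquad(z'+y,E_0)\in\tilde S_\ell .
\end{equation}

Next we find a zero of $\phi$ at which $v$ is transversal to the level set. The vector field $\Xi=\phi_{e'}\partial_e-\phi_e\partial_{e'}$ preserves $\phi$. The vector $G=(\phi_e,\phi_{e'})$ satisfies $G\wedge\Xi G=-\kappa[\phi]$. Flowing from $z_0$ for time $c\delta$, we reach a zero $z_1$ with $|z_1-z_0|\le\delta/4$ and $|G(z_0)\wedge G(z_1)|\ge c\delta^2$. Hence $|\partial_v\phi(z)|\ge\delta^3$ for $z=z_0$ or $z=z_1$.

Let $w$ be any point within $s\delta^4$ of $z-sv/2$. By Taylor's formula, $\phi(w)$ and $\phi(w+sv)$ have opposite signs. So $\phi(w+y_1-y)=0$ for some $y$ on the path, and \eqref{eq:path} gives $(w+y_1,E_0)\in\tilde S_\ell\subset S_{\ell-1}$. These points $w$ fill a set of measure at least $(s\delta^4)^d=\exp(-C\ell^{\sigma/2})$. This contradicts (LDT) at scale $\ell-1$, and the claim is proved.

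By Lemma~\ref{lem:steep}, after removing a set of $\omega$ of measure $\ell^CK^{-1}+r/2$, we have $\omega n\notin T_\omega$ for all $K\le|n|\le K'$.

\smallskip
\emph{Step 3: the curved part.} Fix such $\omega,n$ and any $E\in J$. Let $\Gamma$ be the smooth hypersurface formed by the zeros of $f(\cdot,E)$ in $(-2,3)^d$ at which $\nabla f\ne0$. Let $\Gamma'=\{x\in\Gamma:(x+\omega n,E)\in\tilde S_\ell\}$, and let $\Gamma''$ be the boundary of $\Gamma'$ relative to $\Gamma$. Then $\Gamma''$ has degree at most $\ell^C$ and dimension at most $d-2$.

Let $x\in Z(E,n)$ with $|\kappa[f](x,E)|\ge\delta$. Then $|\nabla f(x,E)|\ge c\sqrt\delta$. So all zeros within $\delta$ of $x$ are joined to $x$ by arcs in $\Gamma$ of length at most $C\delta$. Since $\omega n\notin T_\omega$, one of these zeros is not in $\Gamma'$. Thus $\dist(x,\Gamma'')\le C\delta$. The projection of $\Gamma''$ onto a coordinate hyperplane is a null set. By (S3), the curved points therefore contribute at most $\ell^C\delta$.

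Finally, $\ell^C(\delta+e^{-6\ell''})\le\exp(-\ell^{2\eta})$. The last assertion follows from the corresponding assertions of Lemmas~\ref{lem:steep} and \ref{lem:drop}.
\end{proof}

\section{Persistence of Level Sets: Proof of Theorem C}\label{sec:C}

Let $\ell_0$ be a large integer, depending on $\alpha$, and let $\eps$ be small in terms of $\ell_0$. Since $2/\eta$ is an integer, we can set
\[
\ell_{k+1}=\ell_k^{2/\eta},\qquad\mu_k=e^{-\ell_k^2},\qquad N_0=0,\qquad N_k=\ell_{k+1}^{\,C_3}\quad(k\ge1).
\]
The integer $C_3\ge3$ is chosen below and does not depend on $\ell_0$.

\begin{defi}
A pair $(x,E)$ is \emph{$k$-admissible} if for each $1\le j\le k$ all sites with $N_{j-1}<|n|\le N_j$ are $(\ell_j+2)$-regular for it. An energy $E\in J$ is \emph{$k$-crossed} if there are a cube $\cQ\subset[-1,2]^d$ and points $x_\pm\in\cQ$ such that $(x,E)$ is $k$-admissible for all $x\in\cQ$, and
\[
\dist(x_\pm,\partial\cQ)\ge\mu_k,\qquad\pm F_{N_k}(x_\pm,E)\ge\mu_k .
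\]
\end{defi}

Lemma~\ref{lem:patch} applies at every $k$-admissible pair, with $A=\ell_1+2$ and any $N\le N_k$.

\begin{prop}\label{prop:cross}
Outside a set of $\omega$ of measure less than $\alpha/2$, every energy that is $k$-crossed for some $k\ge0$ belongs to $\Sigma_\omega$.
\end{prop}

\begin{proof}
If $E$ is $k$-crossed, then $F_{N_k}(\cdot,E)$ vanishes somewhere in $\cQ$. By Lemma~\ref{lem:patch}(b), $\dist(E,\Sigma_\omega)\le e^{-\gamma N_k/2}$. So it suffices to show that a $k$-crossed energy is $(k+1)$-crossed. We remove the exceptional set of Proposition~\ref{prop:LDT}. Put $\ell=\ell_{k+1}$ and $M=\ell^3$. Note that $r=\exp(-\ell^\eta)=\mu_k$.

\smallskip
We first define $f$. For $k\ge1$, take the ratio of determinants that defines $F_M$. Replace each $W(x+\omega n)$ in it by a real polynomial in $(x,\omega)$ of degree at most $M^C$, with error at most $e^{-M}$ for $x$ in a fixed complex neighborhood of $[-2,3]^d$. For $k=0$, let $f$ be such an approximation of $F_0$, independent of $\omega$. In both cases the degree of $f$ is at most $\ell^{C_1}$, with a constant $C_1$.

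For $k\ge1$ we have $M\le N_k$. By \eqref{eq:res}, $|f-F_M|\le e^{-M/2}$ on the complex polydisk of radius $e^{-3(\ell_k+2)}$ about a $k$-admissible pair. Cauchy's estimates and Lemma~\ref{lem:patch}(a) now show that $f$ is tame at all $k$-admissible pairs in $X$, and that
\begin{equation}\label{eq:fF}
|f-F_{N_j}|\le e^{-c\ell^3}\le\mu_{k+1}\quad\text{at $j$-admissible pairs in $X$},\qquad j=k,\ k+1 .
\end{equation}
For $k=0$ the same statements hold because $\eps$ is small.

Apply Proposition~\ref{prop:level} with $K=N_k+1$ and $K'=N_{k+1}$, and choose $C_3\ge C_2+3$. For $k=0$, neither $f$ nor $\tilde S_\ell$ depends on $\omega$. The excluded sets have total measure at most $\sum_{k\ge0}(\ell_{k+1}^{-3}+\mu_k)$, which is less than $\alpha/4$ for large $\ell_0$.

\smallskip
Let $E$ be $k$-crossed. Join $x_-$ to $x_+$ by a broken line $\Gamma$ made of at most $d$ segments, parallel to distinct axes. For $|u|\le\mu_k^2$, the translate $\Gamma+u$ lies in $\cQ$, at distance at least $\mu_k/2$ from $\partial\cQ$. Also $\pm f(x_\pm+u,E)\ge\mu_k/2$. These $u$ form a set of measure at least $\exp(-2d\ell^\eta)$.

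By Proposition~\ref{prop:level}, the set of $u$ for which $\Gamma+u$ meets $Z(E,n)$ for some $N_k<|n|\le N_{k+1}$ has measure at most $N_{k+1}^C\exp(-\ell^{2\eta})$. By tameness and Lemma~\ref{lem:sublevel}, the set
\[
Y=\{x\in\cQ:|f(x,E)|\le2\mu_{k+1}\}
\]
has measure at most $Cr^{-d}\mu_{k+1}^{1/p}\le e^{-c\ell^2}$. By Fubini's theorem we can therefore choose $u$ so that $\Gamma+u$ misses all the sets $Z(E,n)$ and meets $Y$ in length at most $e^{-5\ell}$.

Along $\Gamma+u$ there is an arc contained in $Y$ with endpoints $x_\pm'$ such that $f(x'_\pm,E)=\pm2\mu_{k+1}$. Let $z$ be a zero of $f(\cdot,E)$ on this arc. Since $z\notin Z(E,n)$, we have $(z+\omega n,E)\notin\tilde S_\ell$. So all sites with $N_k<|n|\le N_{k+1}$ are $(\ell+1)$-regular for $(z,E)$.

Let $\cQ'\subset\cQ$ be the cube of radius $e^{-4\ell}$ about $z$. By Lemma~\ref{lem:S}(a), $(x,E)$ is $(k+1)$-admissible for all $x\in\cQ'$. The points $x_\pm'$ lie within $e^{-5\ell}$ of $z$, and $\pm F_{N_{k+1}}(x_\pm',E)\ge\mu_{k+1}$ by \eqref{eq:fF}. Thus $E$ is $(k+1)$-crossed.
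\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $\cQ=[-1,2]^d$, and let $x_\pm\in[0,1]^d$ be a maximum and a minimum point of $W$. Then every $E\in[\min W+\mu_0,\max W-\mu_0]$ is $0$-crossed. By Proposition~\ref{prop:cross},
\begin{equation}\label{eq:bulk}
[\min W+\mu_0,\max W-\mu_0]\subset\Sigma_\omega ,
\end{equation}
and $\mu_0<\alpha$ for large $\ell_0$.
\end{proof}

\section{The Edges of the Spectrum: Proofs of Theorems A, B}

We keep the setting of Section~\ref{sec:C}. As in the treatment of the edges in \cite{GSV19}, the guiding fact is that an eigenvalue is strictly concave near a nondegenerate maximum. Let $x_{\max}$ be the maximum point of $W$. We remove a further set of $\omega$ of measure $C/\ell_0$, so that
\begin{equation}\label{eq:dioph}
\|\omega n\|\ge\ell_0^{-1}|n|^{-\nu-1}\qquad\text{for all }n\ne0 .
\end{equation}
Set
\[
E_*=\max\Sigma_\omega,\qquad\lambda_L(x)=\max\spec H_{Q_L}(x),\qquad\ell_*(j)=\big\lceil(\log(\ell_0j))^{4/\sigma}\big\rceil .
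\]
Then $|E_*-\max W|\le C\eps$, and $\lambda_L(x)$ increases to $E_*$ as $L\to\infty$. By Proposition~\ref{prop:LDT}(b) and the variational principle,
\begin{equation}\label{eq:top}
(x,E_*)\in S_L\quad\Longrightarrow\quad\lambda_L(x)\ge E_*-e^{-L^\sigma}.
\end{equation}
For each $L$ there is some $x$ with $(x,E_*)\in S_L$. Otherwise Lemma~\ref{lem:max}(b) would keep $\lambda_N(x)$ away from $E_*$ for all $N$. By Lemma~\ref{lem:S}(a) and compactness, there is $x_*\in[0,1]^d$ with $(x_*,E_*)\in S_L$ for all $L$. By Lemma~\ref{lem:S}(b), $\|x_*-x_{\max}\|\le C\eps^{1/4}$.

Suppose that each site $n\in Q_N'$ is $\ell_*(|n|)$-regular for $(x_*,E_*)$. Then Lemma~\ref{lem:patch} applies with radius $r_N=e^{-4\ell_*(N)}$ and $A=A(\ell_0)$. On the cube $|x-x_*|\le r_N$, the function $\phi_N=F_N(\cdot,E_*)$ satisfies
\begin{equation}\label{eq:concave}
\phi_N\le0,\qquad D^2\phi_N\le-c .
\end{equation}
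An eigenvalue of $H_{Q_N}(x)$ within $r_N$ of $E_*$ is a zero of $F_N(x,\cdot)$, and $|\partial_EF_N+1|\le\eps$. So on the same cube, for $\delta\le r_N$,
\begin{equation}\label{eq:near}
\lambda_N(x)\ge E_*-\delta\quad\Longrightarrow\quad\phi_N(x)\ge-2\delta .
\end{equation}

\begin{lemma}\label{lem:edge}
Every site $n\ne0$ is $\ell_*(|n|)$-regular for $(x_*,E_*)$.
\end{lemma}

\begin{proof}
We prove by induction, for all $L$ above a large constant, that
\begin{equation}\label{eq:claim}
(x,E_*)\in S_L\quad\Longrightarrow\quad\|x+\omega m-x_*\|\le\exp(-L^{\sigma/2})\text{ for some }|m|\le2L ,
\end{equation}
with $m=0$ if $L\le\log(1/\eps)$.

First we check that \eqref{eq:claim} for $L=\ell_*(|n|)$ implies that the site $n\neq0$ is $L$-regular. If it is not, then $\|\omega(n+m)\|\le\exp(-(\log(\ell_0|n|))^2)$, and \eqref{eq:dioph} forces $n=-m$. This is impossible for $L\le\log(1/\eps)$, where $m=0$. It is also impossible for larger $L$, where $|n|>2L$ because $\eps$ is small.

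For $L\le\log(1/\eps)$, Lemma~\ref{lem:S}(b) puts both $x$ and $x_*$ within $Ce^{-L/4}$ of $x_{\max}$, and \eqref{eq:claim} follows. Now let $L>\log(1/\eps)$, assume \eqref{eq:claim} at smaller scales, and put $N=3L$. Since $\ell_*(N)<L$, the previous paragraph shows that \eqref{eq:concave} and \eqref{eq:near} are available for this $N$. Note that $r_N\ge\exp(-(\log L)^C)$.

Let $(x,E_*)\in S_L$. By \eqref{eq:top} and Lemma~\ref{lem:max}(b), some site of $Q_L$ is not $L'$-regular for $(x,E_*)$, where $L'=\lfloor L^\sigma/2\rfloor$. By the induction hypothesis there is $|m|\le L+2L'\le2L$ such that $x'=x+\omega m$ satisfies
\[
\|x'-x_*\|\le\exp(-(L')^{\sigma/2})\le r_N .
\]
Since $Q_L\subset m+Q_N$, we have $\lambda_N(x')\ge\lambda_L(x)\ge E_*-e^{-L^\sigma}$. The same lower bound holds for $\lambda_N(x_*)$. By \eqref{eq:near}, $\phi_N\ge-2e^{-L^\sigma}$ at both points. At their midpoint, \eqref{eq:concave} gives
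\[
0\ge-2e^{-L^\sigma}+c\|x'-x_*\|^2 ,
\]
which implies \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For $k\ge1$ let $N=N_k$ and $\rho_k=r_{N_k}$. Then $\rho_k\ge\exp(-(\log\ell_k)^C)$. We show that $E$ is $k$-crossed whenever
\begin{equation}\label{eq:range}
4\mu_k\le E_*-E\le\rho_k^3 .
\end{equation}
Let $\cQ$ be the cube of radius $\rho_k$ about $x_*$. We have $\ell_*(N_j)\le\ell_j$ for all $j\ge1$. So Lemmas~\ref{lem:edge} and \ref{lem:S}(a) show that $(x,E)$ is $k$-admissible for all $x\in\cQ$. Take $x_+=x_*$. By \eqref{eq:top} and \eqref{eq:near},
\[
F_N(x_+,E)\ge\tfrac12(E_*-E)-2e^{-N^\sigma}\ge\mu_k .
\]
Fix $v$ with $|v|=\rho_k/2$. By \eqref{eq:concave}, one of the points $x_*\pm v$, which we call $x_-$, satisfies $\phi_N(x_-)\le-c\rho_k^2$. Then
\[
F_N(x_-,E)\le-c\rho_k^2+2\rho_k^3\le-\mu_k .
\]
Thus $E$ is $k$-crossed, and $E\in\Sigma_\omega$ by Proposition~\ref{prop:cross}.

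We have $\rho_{k+1}^3\ge4\mu_k$ for all $k\ge0$. Hence the ranges \eqref{eq:range} cover $0<E_*-E\le4\mu_0$. Since $E_*-4\mu_0<\max W-\mu_0$, it follows from \eqref{eq:bulk} that $[\min W+\mu_0,\max\Sigma_\omega]\subset\Sigma_\omega$. The same argument for $-H(x)$ gives $[\min\Sigma_\omega,\max W-\mu_0]\subset\Sigma_\omega$. So $\Sigma_\omega$ is an interval. Running the argument with $\alpha/2$ in place of $\alpha$ keeps the total exceptional measure below $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may subtract the mean of $V$. After rescaling $V$ and $\eps$, the Fourier coefficients $t(n)=\hat V(n)$ satisfy \eqref{eq:t} for some $\gamma$. Consider the unitary map from $L^2(\T^\nu\times\Z^d)$ to $L^2(\T^d\times\Z^\nu)$ given by
\[
(U\phi)(x,n)=\sum_{m\in\Z^d}\int_{\T^\nu}\phi(\theta,m)\,e^{-2\pi i(n\cdot\theta+m\cdot(x+\omega n))}\,d\theta .
\]
It carries the direct integral over $\theta$ of $\Delta+\eps V(\theta+\omega^{\mathsf T}m)$ to the direct integral over $x$ of the operators \eqref{eq:H} with $W(x)=2\sum_{j=1}^d\cos2\pi x_j$. Both families are norm continuous, and both shifts are minimal. So in each family the spectrum does not depend on the phase and equals the spectrum of the direct integral. Hence the spectrum in question is $\Sigma_\omega$. The function $W$ has a unique maximum at $0$ and a unique minimum at $(\frac12,\dots,\frac12)$, both nondegenerate. Theorem~\ref{thm:B} applies.
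\end{proof}

\end{document}
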